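\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=27mm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\bn}{\mathbf n}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dimH}{\dim_{\mathrm H}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
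\newcommand{\BC}{\textup{(BC)}}
\newcommand{\UBC}{\textup{(UBC)}}
\numberwithin{equation}{section}

\title[Projections in fractal sets of directions]{The Marstrand--Mattila projection theorem for fractal sets of directions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $\nu$ be an Ahlfors regular measure on $\R$ of any positive dimension, and let $\pi_\theta(x,y)=x+\theta y$. We prove that every Borel set $A\subset\R^2$ satisfies $\dimH\pi_\theta A=\min\{1,\dimH A\}$ for $\nu$-almost every $\theta$, and that $\pi_\theta A$ has positive length for $\nu$-almost every $\theta$ if $\dimH A>1$. The theorem holds for projections $\R^d\to\R^k$ whenever the measure on directions branches at most scales, and it comes with the expected lower bound for the fibres. As applications we obtain a compact set of directions of box dimension zero that works for all Borel sets, and we show that self-similar sets of dimension greater than one in any $\R^d$ have pinned distance sets of positive length. The proof starts from the observation of Jin and Sahlsten that differences of smoothings can be split and rescaled at no cost in $L^1$. In $L^q$ with $q$ close to $1$ the cost is small enough to be cancelled by a weak Fourier estimate for $\nu$.
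\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

\subsection{Background}
Write $\pi_\theta(x,y)=x+\theta y$, and let $A\subset\R^2$ be a Borel set of Hausdorff dimension $s$. Marstrand \cite{Marstrand} proved that, for Lebesgue-almost every slope $\theta$,
\begin{equation}\label{eq:marstrand}
 \dimH\pi_\theta A=\min\{1,s\},\qquad\text{and}\qquad
 \LL^1(\pi_\theta A)>0\ \text{ if }s>1.
\end{equation}
Mattila \cite{Mattila75} extended this to all dimensions. It is natural to ask which singular measures $\nu$ can replace Lebesgue measure here. For example, does \eqref{eq:marstrand} hold for every Borel set when the slope is drawn from the middle-third Cantor measure?

The known answers for general sets use only the dimension of $\nu$. Suppose that $\nu(B(\theta,r))\le Cr^\tau$. Kaufman \cite{Kaufman68} proved \eqref{eq:marstrand} for $\nu$-almost every $\theta$ when $s\le\tau$, and Falconer \cite{Falconer82} proved it when $s>2-\tau$. In the remaining range, the work of Bourgain \cite{Bourgain} and of Orponen and Shmerkin \cite{OS} led to the bound
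\[
 \dimH\pi_\theta A\ge\min\{1,s,(s+\tau)/2\}
\]
of Ren and Wang \cite{RW}. These results are sharp if nothing else is known about $\nu$, by examples going back to Kaufman and Mattila \cite{KM}. For the Cantor measure they leave \eqref{eq:marstrand} undecided when $0.64\le s\le1.36$. In particular they do not decide it near the critical dimension $s=1$.

In the classical examples the exceptional slopes are very well approximable by rationals. Weiss \cite{Weiss} showed that such numbers form a null set for the Cantor measure, and Kleinbock, Lindenstrauss and Weiss \cite{KLW} extended this to a large class of fractal measures. So these particular examples are not obstructions. In this paper we show that there are no obstructions at all. The full theorem holds, for every Borel set and in all dimensions, provided that $\nu$ branches at most scales. The dimension of $\nu$ can be arbitrarily small.

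\subsection{Main results}
Let $d=k+l$ with $k,l\ge1$, and let $\M$ be the space of real $k\times l$ matrices with the operator norm. For $\theta\in\M$ define
\[
 \pi_\theta:\R^k\times\R^l\to\R^k,\qquad \pi_\theta(x,y)=x+\theta y.
\]
Up to a linear isomorphism of the target, this is the orthogonal projection onto $(\ker\pi_\theta)^\perp$. These planes form a standard chart of the Grassmannian.

Let $\nu$ be a probability measure on $\M$. A \emph{tree model} for $\nu$, with constant $D\ge1$, consists of a probability space $(\Omega,\Pp)$, refining finite partitions $\PP_0,\PP_1,\ldots$ of $\Omega$, and a random matrix $\theta$ with law $\nu$. We require that $|\theta|\le D$, and that the values of $\theta$ on each cell of $\PP_j$ form a set of diameter at most $D2^{-j}$. Define the random variables
\[
 \gamma_j=4^j\min_{|u|=|v|=1}\Var(u\cdot\theta v\mid\PP_j),\qquad
 N_n(\kappa)=\#\{0\le j<n:\gamma_j<\kappa\}.
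\]
Thus $N_n(\kappa)$ counts the scales at which $\nu$ fails to spread out. We say that $\nu$ satisfies
\begin{description}[leftmargin=4em,labelwidth=3.5em,labelsep=.5em]
\item[(BC)] the \textbf{branching condition} if it has a tree model in which, almost surely,
\[
 \lim_{\kappa\downarrow0}\ \limsup_{n\to\infty}N_n(\kappa)/n=0;
\]
\item[(UBC)] the \textbf{uniform branching condition} if it has a tree model in which $\gamma_j\ge\kappa$ for some constant $\kappa>0$ and all $j$.
\end{description}
The following examples are verified in Section~\ref{subsec:examples}.
\begin{enumerate}[label=(\alph*)]
\item Compactly supported Ahlfors regular measures on $\R$ of positive dimension satisfy \UBC. So do all compactly supported doubling and absolutely decaying measures on $\M$.
\item For $k=1$, self-similar measures on $\R^l$ that are not supported on an affine hyperplane satisfy \UBC. Overlaps and rotations are allowed.
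\item For $k=l=1$, ergodic measures of positive entropy for $\theta\mapsto b\theta\bmod1$, $b\ge2$, satisfy \BC.
\item If the entries of $\theta$ are independent and their laws satisfy \BC, or \UBC, then so does the law of $\theta$.
\end{enumerate}

Our first theorem makes no structural assumption on the projected set.

\begin{theorem}\label{thm:sets}
Let $\nu$ satisfy \BC, and let $A\subset\R^d$ be a nonempty Borel set. Then, for $\nu$-almost every $\theta$,
\begin{equation}\label{eq:main}
 \dimH\pi_\theta A=\min\{k,\dimH A\},\qquad\text{and}\qquad
 \LL^k(\pi_\theta A)>0\ \text{ if }\dimH A>k.
\end{equation}
Moreover, for $\nu$-almost every $\theta$ and every $0\le t<\dimH A-k$, the inequality $\dimH(A\cap\pi_\theta^{-1}\{z\})>t$ holds on a set of $z$ of positive Lebesgue measure.
\end{theorem}

In particular, the set of slopes for which \eqref{eq:marstrand} fails never contains an Ahlfors regular set of positive dimension.

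Theorem~\ref{thm:sets} is deduced from a statement about measures. We write $\mu_\theta=(\pi_\theta)_*\mu$, and $\mu_{\theta,z}$ for the conditional measure of $\mu$ on $\pi_\theta^{-1}\{z\}$. The dimension of a measure $\rho$ means $\dimH\rho=\inf\{\dimH E:\rho(E)>0\}$.

\begin{theorem}\label{thm:measures}
Let $\nu$ satisfy \BC. Let $\mu$ be a compactly supported probability measure on $\R^d$ with $\mu(B(p,r))\le Cr^s$ for all $p$ and $r$. Then the following hold for $\nu$-almost every $\theta$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $s\le k$, then $\dimH\mu_\theta\ge s$.
\item If $s>k$, then $\mu_\theta$ has a density $f_\theta\in L^q(\R^k)$ for some $q>1$, and $\dimH\mu_{\theta,z}\ge s-k$ for $\mu_\theta$-almost every $z$.
\end{enumerate}
If $s>k$ and \UBC\ holds, then $\int\|f_\theta\|_q^q\dd\nu(\theta)<\infty$ for some fixed $q>1$.
\end{theorem}

Both theorems rest on one estimate at a single scale. Fix a Schwartz function $\phi$ on $\R^k$ such that $\widehat\phi=1$ on $\{|\xi|\le1\}$ and $\widehat\phi=0$ outside $\{|\xi|\le2\}$. Put $\phi_n(z)=2^{nk}\phi(2^nz)$ and $\psi_n=\phi_n-\phi_{n-1}$. Then $\mu_\theta*\psi_n$ is the difference between two consecutive smoothings of $\mu_\theta$. Let $\DD_n$ be the family of dyadic cubes of side $2^{-n}$.

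\begin{theorem}\label{thm:estimate}
Let $0<\eps<1$ and $\eta=(\eps/6l)^2$. For all $\kappa>0$ and $D\ge1$ there are $q\in(1,2)$ and $C\ge1$, depending only on $k,l,\eps,\kappa,D$ and $\phi$, with the following property. For every tree model with constant $D$, every finite measure $\mu$ on $[0,1)^d$ and every $n\ge1$,
\begin{equation}\label{eq:estimate}
 \E\bigl[\ind_{\{N_n(\kappa)\le\eta n\}}\|\mu_\theta*\psi_n\|_q^q\bigr]
 \le C\,2^{n(q-1)(k+\eps)}\sum_{P\in\DD_n}\mu(P)^q.
\end{equation}
\end{theorem}

Apart from $\eps$, the right-hand side is what one would get if different cubes $P$ had disjoint projections. The uniformity of the constants lets us reach sets of directions of dimension zero.

\begin{corollary}\label{cor:zero}
There is a probability measure $\nu$ on $\M$, whose support is compact and has box dimension zero, such that every nonempty Borel set $A\subset\R^d$ satisfies \eqref{eq:main} for $\nu$-almost every $\theta$.
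\end{corollary}

Theorem~\ref{thm:sets} also applies to the pinned distance sets $\Delta_\theta A=\{|p-\theta|:p\in A\}$.

\begin{corollary}\label{cor:distance}
Let $\nu$ be a measure on $\R^l$ satisfying \BC\ with $k=1$, and let $A\subset\R^l$ be a nonempty Borel set. For $\nu$-almost every $\theta$ we have $\dimH\Delta_\theta A=\min\{1,\dimH A\}$, and $\LL^1(\Delta_\theta A)>0$ if $\dimH A>1$. In particular, every self-similar set $A\subset\R^l$ with $\dimH A>1$ contains a point $\theta$ with $\LL^1(\Delta_\theta A)>0$.
\end{corollary}

The threshold in the last assertion is $1$ in every ambient dimension. For general sets no threshold below $l/2$ is possible \cite{Falconer85}.

We note that \BC\ cannot be replaced by a lower bound $\tau<1$ for the dimension of $\nu$, because the bounds quoted above are sharp. Also, the exponent $q$ in Theorem~\ref{thm:estimate} has to be close to $1$. Indeed, let $k=l=1$, let $\mu$ be length on $\{0\}\times[0,1)$, and let $\nu$ be $\tau$-regular with $0\in\supp\nu$. The slopes $|\theta|\le c2^{-n}$ contribute at least $c'2^{n(q-1-\tau)}$ to the left-hand side of \eqref{eq:estimate}. Hence $(1-\eps)(q-1)\le\tau$.

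\subsection{Previous work and proof strategy}\label{sec:comparison}
We first describe the closest results, and then the proof and the origin of its ingredients.

\medskip
\noindent\textit{Small sets of directions.}
Earlier improvements on the dimension bounds use either curvature of a smooth family of directions or structure in the projected set. The first approach gives the restricted projection theorems in $\R^d$, $d\ge3$; see \cite{FO,GGW}. The second includes the results of Hochman and Shmerkin \cite{HS} and Shmerkin and Solomyak \cite{SS} on self-similar measures, Orponen's discretised projection theorem for Ahlfors regular sets \cite{Orponen24}, and Wu's theorem on CP-distributions \cite{Wu}. In Theorem~\ref{thm:sets} the regularity is placed on the directions, and the set is arbitrary.

Fiedler and Stull \cite{FS} call a set of directions \emph{universal} for a class of planar sets if each member of the class has a projection of maximal dimension in one of these directions. They constructed universal sets of arbitrarily small positive dimension for sets with equal Hausdorff and packing dimensions, and of dimension zero for Ahlfors regular sets. We know of no earlier universal set of dimension less than one for all Borel sets. Corollary~\ref{cor:zero} provides one of dimension zero, and it also gives positive measure.

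Distance sets of self-similar sets were studied by Orponen \cite{Orponen12} in the plane and by B\'ar\'any \cite{Barany} in $\R^3$. Their conclusions concern dimension.

\medskip
\noindent\textit{Smoothing differences.}
Our starting point is the work of Jin and Sahlsten \cite{JS}. They proved that every $k$-dimensional projection of a self-similar measure in $\R^d$, $d\ge3$, with dense rotations and finite energy above dimension $k$ is absolutely continuous. Their key observation is that the $L^1$ norm of a smoothing difference does not grow when the measure is split into pieces and rescaled. A very weak gain is therefore enough, and they obtain one from mixing of the rotations. Algom, Rodriguez Hertz and Wang \cite{ARW} found the same principle independently, and combined it with $L^q$ bounds for $q$ near $1$. Their general criterion requires the exponents of the measure and of the directions to sum to more than $2$, which is Falconer's condition. We use the same principle without any self-similarity of $\mu$, to remove this condition from the projection theorem itself.

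\medskip
\noindent\textit{Proof strategy.}
Take $k=l=1$ and assume \UBC. Rescale so that the smoothing takes place at scale $1$. Then $\mu$ lives in a horizontal strip of height $2^n$. We divide it into thinner strips, $L$ dyadic scales at a time. If $\lambda=\sum_{\bn}\lambda_{\bn}$ is one such division, and $F_\theta$ and $F_{\theta,\bn}$ are the corresponding smoothing differences, then
\begin{equation}\label{eq:trivial}
 \|F_\theta\|_q^q\le2^{L(q-1)}\sum_{\bn}\|F_{\theta,\bn}\|_q^q.
\end{equation}
For $q=1$ there is no loss, as in \cite{JS}. Our aim is to replace the factor by $2^{\eps L(q-1)}$ on average over $\theta$. For $q$ close to $1$ this requires only a little cancellation.

Suppose the thin strips have height $2^a$, and let $\theta$ vary in a cell of diameter $2^{-a}$. Each $F_{\theta,\bn}$ then essentially keeps its shape and is translated by an amount proportional to $\bn$. On a narrow frequency band, translation is multiplication by a phase. So the problem becomes an inequality for exponential sums $\sum a_{\bn}e^{2\pi i\bn X}$, where $X$ is a rescaled copy of $\theta$. By the argument of Stein and Tomas \cite{Tomas}, this follows from a bound on a high moment of the Fourier transform of the law of $X$. Such \emph{flattening} bounds are known for self-similar measures \cite{Tsujii} and for uniformly non-concentrated measures \cite{RS,Khalil}. We prove the version we need directly. The proof uses the Gaussian behaviour of repeated convolutions, an idea taken from Hochman \cite{Hochman}.

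Each step loses a constant factor, which is absorbed by taking $L$ large after $q$ has been fixed. The pairing of the spatial scale $2^a$ with the parameter scale $2^{-a}$ is borrowed from the fractal uncertainty principle of Dyatlov and Jin \cite{DJ}.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects elementary facts and verifies the examples. Section~\ref{sec:flat} proves the flattening bound and the inequality for exponential sums. Section~\ref{sec:smoothing} proves Theorem~\ref{thm:estimate}, and Section~\ref{sec:measures} proves Theorem~\ref{thm:measures}. Theorem~\ref{thm:sets} and the corollaries are proved in Section~\ref{sec:sets}. Section~\ref{sec:prospects} lists some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and smoothing kernels}
We write $e(t)=e^{2\pi it}$, $\widehat\rho(\xi)=\int e(-\xi\cdot z)\dd\rho(z)$ and $q'=q/(q-1)$. Cells of probability zero are discarded. A \emph{strip of height $2^a$} is a set $\R^k\times Q$, where $Q\subset\R^l$ is a half-open dyadic cube of side $2^a$. For a compactly supported complex measure $\lambda$ on $\R^d$, put $\lambda_\theta=(\pi_\theta)_*\lambda$ and
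\[
 [\lambda]_q=\sum_{P\in\DD_0}|\lambda|(P)^q.
\]
The function $\psi=\psi_0$ has Fourier support in $\{1/2\le|\xi|\le2\}$, and $\psi_n(z)=2^{nk}\psi(2^nz)$. If $\lambda$ is the image of $\mu$ under $p\mapsto2^np$, then
\begin{equation}\label{eq:dilation}
 \|\mu_\theta*\psi_n\|_q^q=2^{nk(q-1)}\|\lambda_\theta*\psi\|_q^q,\qquad
 [\lambda]_q=\sum_{P\in\DD_n}\mu(P)^q.
\end{equation}
The same holds with $\phi$ in place of $\psi$.

\begin{lemma}\label{lem:basic}
Let $1<q\le2$. The constants below do not depend on $q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Let $h$ be a Schwartz function on $\R^k$ and let $|\theta|\le D$. If $\lambda$ is carried by a strip of height $1$, then $\|\lambda_\theta*h\|_q^q\le C(h,D)[\lambda]_q$.
\item Every finite measure $\rho$ on $\R^k$ satisfies
\[
 \sum_{Q\in\DD_n}\rho(Q)^q\le C2^{-nk(q-1)}\|\rho*\phi_n\|_q^q.
\]
\item If a finite measure $\rho$ on a Euclidean space satisfies
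\[
 \sum_{n\ge1}2^{n(q-1)t}\sum_{Q\in\DD_n}\rho(Q)^q<\infty,
\]
then $\dimH\rho\ge t$. This remains true if $q=q_n$ and $t=t_n$ depend on $n$, with the conclusion $\dimH\rho\ge\liminf t_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The unit cubes $P$ in the strip have corners $(x_P,y_0)$, where the $x_P\in\Z^k$ are distinct. Hence
\[
 |\lambda_\theta*h(z)|\le C\sum_P|\lambda|(P)\,(1+|z-x_P-\theta y_0|)^{-k-1}.
\]
The weights are integrable in $z$ and have bounded sum over $P$. The claim follows from H\"older's inequality.

(ii) Choose a Schwartz function $\chi\ge0$ with $\chi\ge1$ on $[-1,1]^k$ and $\supp\widehat\chi\subset B(0,1)$. Let $\chi_n(z)=2^{nk}\chi(2^nz)$. Then $\rho*\chi_n\ge2^{nk}\rho(Q)$ on $Q$, and $\rho*\chi_n=(\rho*\phi_n)*\chi_n$. Apply Young's inequality.

(iii) The cubes $Q\in\DD_n$ with $\rho(Q)>2^{-nt_n}$ have total mass at most the $n$th term of the series. By the Borel--Cantelli lemma, $\rho$-almost every point lies in only finitely many such cubes. The mass distribution principle gives the claim.
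\end{proof}

\subsection{Examples of branching measures}\label{subsec:examples}
We verify the examples (a)--(d) of the introduction.

(a) Following \cite{KLW}, $\nu$ is \emph{absolutely decaying} if there are $C,\alpha>0$ such that
\[
 \nu\{\theta'\in B(\theta,r):\operatorname{dist}(\theta',H)\le\beta r\}
 \le C\beta^\alpha\nu(B(\theta,r))
\]
for all $\theta\in\supp\nu$, $0<r\le1$, $\beta>0$ and affine hyperplanes $H$. A regular measure on $\R$ of positive dimension has this property and is doubling. For a doubling measure, Christ's cubes \cite{Christ} give, after reindexing, refining finite partitions $\PP_j$ of a full-measure subset of $\supp\nu$ with the following property. Each cell $I\in\PP_j$ lies in a ball $B(\theta,2^{-j})$ with $\theta\in\supp\nu$, and $\nu(I)\ge c\,\nu(B(\theta,2^{-j}))$. For a small fixed $\beta$, each slab $\{\theta':|u\cdot\theta'v-t|\le\beta2^{-j}\}$ therefore contains at most half of the mass of $I$. Thus $\gamma_j\ge\beta^2/2$.

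(b) Use the symbolic coding. Let $\PP_j$ consist of the cylinders of the minimal words $w$ whose contraction ratio satisfies $r_w\le2^{-j}$. Conditioned on such a cylinder, $\theta$ is distributed as a similar copy of $\nu$ with ratio $r_w\ge r_{\min}2^{-j}$. The covariance matrix of $\nu$ is positive definite, so $\gamma_j$ is bounded below.

(c) Let $\PP_j$ consist of the $b$-adic intervals of generation $i=\lfloor j/\log_2b\rfloor$. Pass to the two-sided process of digits, with shift $\sigma$. Let $g_i$ be the conditional variance of $\theta$ given the $i$ digits that precede its first digit. Then $\gamma_j\ge g_i\circ\sigma^i$. By martingale convergence, $g_i$ tends almost surely to the variance $g$ given the whole past.

Up to null sets, $\{g=0\}$ is the event that the past determines the future. It is mapped into itself by $\sigma$, so it has probability $0$ or $1$. Positive entropy excludes probability $1$. By the ergodic theorem, the upper density of $\{i:g_i\circ\sigma^i<\kappa\}$ is at most $\Pp\{\inf_{i\ge i_0}g_i<\kappa\}$, for every $i_0$. Letting $i_0\to\infty$ and then $\kappa\downarrow0$ gives \BC.

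(d) Use the product of the tree models. Since $\Var(u\cdot\theta v\mid\PP_j)=\sum_{a,b}u_a^2v_b^2\Var(\theta_{ab}\mid\PP_j)$, the value of $\gamma_j$ is at least the minimum of its values for the entries.

\section{Flattening of the measure on directions}\label{sec:flat}

In this section $0<\eps<1/4$, $\kappa>0$ and $D\ge1$ are fixed. We consider a probability space with refining finite partitions $\QQ_0,\QQ_1,\ldots$, where $\QQ_0$ is trivial. Let $X$ be a random vector in $\R^l$ whose values on each cell of $\QQ_j$ have diameter at most $D2^{-j}$. Call the level $j$ \emph{good} at a point $\omega$ if, on the cell of $\omega$,
\[
 \Var(v\cdot X\mid\QQ_j)\ge\kappa4^{-j}\qquad\text{for all unit vectors }v.
\]
Given an integer $L\ge1$, let $G$ be any event on which at most $\eps L$ of the levels $0\le j<L$ are not good. Let $\rho(E)=\Pp(G\cap\{X\in E\})$.

\subsection{Sums of independent copies}

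\begin{lemma}\label{lem:flat}
There are an integer $K\ge1$ and a constant $C$, depending only on $l,\eps,\kappa,D$, such that, with $m=4^K$ and for every multiple $L$ of $K$,
\[
 \sum_{\bn\in\Z^l,\ |\bn|_\infty\le2^L}|\widehat\rho(\bn)|^{2m}\le C2^{4l\eps L}.
\]
\end{lemma}
\begin{proof}
We choose $K$ below, with $D^24^{-K}\le\kappa/2$. Take $2m$ independent copies of the probability space, and put
\[
 Y=X^{(1)}+\cdots+X^{(m)}-X^{(m+1)}-\cdots-X^{(2m)}.
\]
Let $G^*$ be the event that $G$ occurs in every copy. Then $|\widehat\rho(\bn)|^{2m}=\E[\ind_{G^*}e(\bn\cdot Y)]$.

We sum this identity against the coefficients of the Fej\'er kernel of order $2^{L+1}$ in each coordinate. These are at least $2^{-l}$ for $|\bn|_\infty\le2^L$. The kernel is nonnegative and at most $C\prod_{a=1}^l2^L(1+2^L\operatorname{dist}(x_a,\Z))^{-2}$. Since $|Y|\le mD$, the sum in the lemma is at most a constant depending on $l,m,D$ times
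\[
 2^{lL}\sup_{x\in\R^l}\Pp\bigl(G^*\cap\{|Y-x|\le2^{-L}\}\bigr).
\]
It is therefore enough to prove, for each fixed $x$, that
\begin{equation}\label{eq:smallball}
 \Pp\bigl(G^*\cap\{|Y-x|\le2^{-L}\}\bigr)\le C2^{-lL+4l\eps L}.
\end{equation}

Let $\mathcal F_j$ be generated by the partitions $\QQ_j$ of all the copies. Define
\[
 Y_j=\E[Y\mid\mathcal F_j],\qquad V_j=\exp\bigl(-2^{j-K}|Y_j-x|\bigr).
\]
Call $j$ a \emph{majority level} if it is good in at least $m$ copies. This event belongs to $\mathcal F_j$. We claim that
\begin{equation}\label{eq:drift}
 \E[V_{j+K}\mid\mathcal F_j]\le
 \begin{cases}
 C_0\,2^{-l(1-\eps)K}V_j&\text{at a majority level},\\
 C_0V_j&\text{at any level},
 \end{cases}
\end{equation}
where $C_0$ depends on $l,\eps,\kappa,D$ but not on $K$.

Condition on $\mathcal F_j$, and put $u=2^j(Y_j-x)$ and $Z=2^j(Y_{j+K}-Y_j)$. Since $\sqrt m=2^K\ge2$, we have $V_j=e^{-|u|/\sqrt m}$ and
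\begin{equation}\label{eq:V}
 V_{j+K}=e^{-|u+Z|}\le V_j\,e^{|Z|/\sqrt m}\,e^{-|u+Z|/2}.
\end{equation}
The vector $Z$ is a sum of $2m$ independent centred vectors of length at most $D$. Hoeffding's lemma, applied to each coordinate, gives
\begin{equation}\label{eq:hoeffding}
 \E e^{|Z|/(\eps\sqrt m)}\le C(l,\eps,D).
\end{equation}
This proves the second bound in \eqref{eq:drift}.

Let $Z'$ be a summand coming from a copy in which $j$ is good. By the law of total variance, $\Var(v\cdot Z')\ge\kappa-D^24^{-K}\ge\kappa/2$ for all unit $v$. Let $Z''$ be an independent copy of $Z'$. Using $\cos t\le1-t^2/4$ for $|t|\le1$, we find for $|\xi|\le1/(4\pi D)$ that
\[
 |\E e(\xi\cdot Z')|^2=\E\cos\bigl(2\pi\xi\cdot(Z'-Z'')\bigr)\le e^{-\kappa|\xi|^2}.
\]
At a majority level it follows that $|\E e(\xi\cdot Z)|\le e^{-m\kappa|\xi|^2/2}$ in this ball. Majorise the indicator of a unit ball by a nonnegative Schwartz function with Fourier support in $\{|\xi|\le1/(4\pi D)\}$. This gives Esseen's bound
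\[
 \sup_{w\in\R^l}\Pp\{|Z-w|\le1\}\le C\int_{\R^l}e^{-m\kappa|\xi|^2/2}\dd\xi\le C2^{-lK},
\]
with constants depending only on $l,\kappa,D$. Summing over a cover of $\R^l$ by unit balls, we get $\E e^{-|u+Z|/2}\le C2^{-lK}$. Apply H\"older's inequality with exponents $1/\eps$ and $1/(1-\eps)$ to \eqref{eq:V}, and use \eqref{eq:hoeffding}. This proves the first bound in \eqref{eq:drift}.

Now fix $K$ so large that also $C_0\le2^{\eps K}$. For $0\le r<K$, let $g_{r,i}$ be the number of majority levels among $r,r+K,\ldots,r+(i-1)K$. By \eqref{eq:drift}, the sequence
\[
 M_{r,i}=V_{r+iK}\,2^{-\eps Ki}\,2^{l(1-\eps)Kg_{r,i}},\qquad i\ge0,
\]
is a nonnegative supermartingale. Hence $\E M_{r,L/K}\le1$.

Suppose that the event in \eqref{eq:smallball} occurs. Among the levels $j<L$ of all the copies, at most $2m\eps L$ are not good. So at most $2\eps L$ of the levels $j<L$ are not majority levels, and $g_{r,L/K}\ge(1-2\eps)L/K$ for some $r$. Also $|Y_{r+L}-x|\le(1+2mD)2^{-L}$, so $V_{r+L}\ge e^{-1-2mD}$. For this $r$ we obtain
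\[
 M_{r,L/K}\ge e^{-1-2mD}\,2^{-\eps L+l(1-\eps)(1-2\eps)L}
 \ge e^{-1-2mD}\,2^{lL-4l\eps L}.
\]
Markov's inequality and a sum over $r$ give \eqref{eq:smallball}.
\end{proof}

\subsection{Exponential sums}
We now convert Lemma~\ref{lem:flat} into the inequality that will improve \eqref{eq:trivial}. Let $\mathcal N=\{0,\ldots,2^L-1\}^l$, and define $q\in(1,2)$ by $q'=4m$. Note that $q$ does not depend on $L$. Define the weight
\begin{equation}\label{eq:weight}
 w=\ind_G+2^{-lL(q-1)}\ind_{G^c}.
\end{equation}

\begin{proposition}\label{prop:sums}
There is $C_1=C_1(l,\eps,\kappa,D)$ such that, for every multiple $L$ of $K$ and all complex numbers $a_{\bn}$,
\[
 \E\Bigl[w\,\Bigl|\sum_{\bn\in\mathcal N}a_{\bn}e(-\bn\cdot X)\Bigr|^q\Bigr]
 \le C_12^{4l\eps L(q-1)}\sum_{\bn\in\mathcal N}|a_{\bn}|^q.
\]
\end{proposition}
\begin{proof}
Let $F(x)=\sum a_{\bn}e(-\bn\cdot x)$ and $\widetilde a_{\bn}=\overline{a_{-\bn}}$. Since $2/q=1+1/(2m)'$, the inequalities of H\"older and Young and Lemma~\ref{lem:flat} give
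\[
 \int|F|^2\dd\rho=\sum_{|\bn|_\infty\le2^L}(a*\widetilde a)_{\bn}\,\widehat\rho(\bn)
 \le\|a\|_q^2\,\bigl(C2^{4l\eps L}\bigr)^{1/(2m)}.
\]
The measure $\rho$ has mass at most one, and $q/(4m)=q-1$. Therefore
\[
 \int|F|^q\dd\rho\le\bigl(C2^{4l\eps L}\bigr)^{q-1}\|a\|_q^q.
\]
On $G^c$ we use the pointwise bound $|F|^q\le2^{lL(q-1)}\|a\|_q^q$. Its contribution is at most $\|a\|_q^q$.
\end{proof}

\section{The estimate for smoothing differences}\label{sec:smoothing}

In this section we prove Theorem~\ref{thm:estimate}. Put $\eps_0=\eps/(6l)$, so that $\eta=\eps_0^2$. Let $K$, $q$ and $C_1$ be given by Section~\ref{sec:flat}, with $(\eps_0,\kappa/4,2D)$ in place of $(\eps,\kappa,D)$. The integer $L$ is a multiple of $K$ and will be fixed in Section~\ref{subsec:conclusion}.

For $i\ge0$, let $G_i$ be the event that $\gamma_j<\kappa$ for at most $\eps_0L$ of the levels $iL\le j<(i+1)L$. Let $w_i$ be the weight \eqref{eq:weight} associated with $G_i$, and put
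\[
 W_0=1,\qquad W_i=w_0w_1\cdots w_{i-1}.
\]
Then $W_i$ is constant on each cell of $\PP_{iL}$.

\subsection{Narrow frequency bands}
By a smooth partition of unity, $\psi$ is a finite sum of Schwartz functions $h$ with
\begin{equation}\label{eq:band}
 \supp\widehat h\subset B(\xi_0,2^{-L})\qquad\text{for some }1/2\le|\xi_0|\le2.
\end{equation}
The decomposition depends only on $\psi$ and $L$. Fix one such $h$, and write $T_\theta\lambda=\lambda_\theta*h$. Thus
\[
 \widehat{T_\theta\lambda}(\xi)=\widehat h(\xi)\int e(-\xi\cdot\pi_\theta p)\dd\lambda(p).
\]

We need Bernstein's inequality on this band. Put $\zeta=2^L(\xi-\xi_0)$. On $B(\xi_0,2^{-L})$ each coordinate $\zeta_a$ agrees with $\zeta_a\widehat\phi(\zeta)$, which is the Fourier transform of a function whose $L^1$ norm is independent of $L$ and $\xi_0$. For $c\in\M$ with $|c|\le D$, define
\[
 \Lambda_c(\xi)=\bigl(c^T\zeta,\ c^T\xi\bigr)\in\R^{2l}.
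\]
Since $\xi=\xi_0+2^{-L}\zeta$, there is a constant $\Gamma=\Gamma(k,D,\phi)$, \emph{independent of $L$}, with the following property. Each coordinate of $2\pi\Lambda_c$, acting as a Fourier multiplier on the functions in $L^q$ with Fourier support in $B(\xi_0,2^{-L})$, has norm at most $\Gamma$.

\subsection{Passing to thinner strips}

\begin{proposition}\label{prop:induction}
Let $B=C_1e^{4l\Gamma}2^{4l\eps_0L(q-1)}$. For every $i\ge0$ and every compactly supported complex measure $\lambda$ carried by a strip of height $2^{iL}$,
\[
 \E\bigl[W_i\|T_\theta\lambda\|_q^q\bigr]\le C(h,D)\,B^i\,[\lambda]_q.
\]
\end{proposition}
\begin{proof}
The case $i=0$ is Lemma~\ref{lem:basic}(i). Assume the claim for $i$, put $a=iL$, and let $\lambda$ be carried by $\R^k\times(y_0+[0,2^{a+L})^l)$. Write the points of this strip as $p=(x,y)$, with
\[
 y=y_0+2^a(\bn+t),\qquad \bn\in\mathcal N,\quad t\in[0,1)^l.
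\]
Let $b(p)=(2^{-L}\bn,t)\in[0,1]^{2l}$. For a multi-index $\alpha\in\Z_{\ge0}^{2l}$, let $\lambda_{\bn,\alpha}$ be the restriction of the measure $b^\alpha\lambda$ to the strip of height $2^a$ with index $\bn$. These measures do not depend on $\theta$, and
\begin{equation}\label{eq:mass}
 \sum_{\bn\in\mathcal N}[\lambda_{\bn,\alpha}]_q\le[\lambda]_q\qquad\text{for every }\alpha.
\end{equation}

Fix a cell $I\in\PP_a$ and two points $\omega,\omega'\in I$. Put $\theta=\theta(\omega)$, $\theta'=\theta(\omega')$ and $c=2^a(\theta-\theta')$, so that $|c|\le D$. For $p$ in the strip,
\[
 \xi\cdot\pi_\theta p
 =\xi\cdot\pi_{\theta'}p+\xi\cdot(\theta-\theta')y_0+\xi_0\cdot c\bn+\Lambda_c(\xi)\cdot b(p).
\]
Expanding $e(-\Lambda_c(\xi)\cdot b)$ in powers of $b$ gives
\[
 \widehat{T_\theta\lambda}(\xi)
 =e\bigl(-\xi\cdot(\theta-\theta')y_0\bigr)
 \sum_\alpha\frac{(-2\pi i\Lambda_c(\xi))^\alpha}{\alpha!}
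 \sum_{\bn\in\mathcal N}e(-\xi_0\cdot c\bn)\,\widehat{T_{\theta'}\lambda_{\bn,\alpha}}(\xi).
\]
The first factor represents a translation and does not change the $L^q$ norm. The multiplier with index $\alpha$ has norm at most $\Gamma^{|\alpha|}/\alpha!$, so the series converges absolutely in $L^q$. The numbers $p_\alpha=e^{-2l\Gamma}\Gamma^{|\alpha|}/\alpha!$ sum to one. By the triangle inequality, Jensen's inequality and $q\le2$,
\begin{equation}\label{eq:taylor}
 \|T_\theta\lambda\|_q^q
 \le e^{4l\Gamma}\sum_\alpha p_\alpha\int_{\R^k}
 \Bigl|\sum_{\bn\in\mathcal N}e(-\xi_0\cdot c\bn)\,T_{\theta'}\lambda_{\bn,\alpha}(z)\Bigr|^q\dd z.
\end{equation}

Keep $\omega'$ fixed and let $\omega$ have the conditional law on $I$. Put $X=2^a\theta^T\xi_0$, and let $\QQ_j$ be the restriction of $\PP_{a+j}$ to $I$. The values of $X$ on a cell of $\QQ_j$ have diameter at most $2D2^{-j}$. Since $|\xi_0|\ge1/2$,
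\[
 \Var(v\cdot X\mid\QQ_j)\ge\tfrac14\gamma_{a+j}4^{-j}\qquad(|v|=1).
\]
So Proposition~\ref{prop:sums} applies, with $G=G_i\cap I$. We have $\xi_0\cdot c\bn=\bn\cdot X(\omega)-\bn\cdot X(\omega')$. For each $\alpha$ and $z$, we use the proposition with the coefficients
\[
 a_{\bn}=e(\bn\cdot X(\omega'))\,T_{\theta'}\lambda_{\bn,\alpha}(z),
\]
which do not depend on $\omega$. Then \eqref{eq:taylor} gives
\[
 \E\bigl[w_i\|T_\theta\lambda\|_q^q\bigm|I\bigr]
 \le B\sum_\alpha p_\alpha\sum_{\bn\in\mathcal N}\|T_{\theta'}\lambda_{\bn,\alpha}\|_q^q.
\]
The left-hand side does not depend on $\omega'$. Multiply by $W_i$, which is constant on $I$, and average over $\omega'\in I$ and then over $I$. We obtain
\[
 \E\bigl[W_{i+1}\|T_\theta\lambda\|_q^q\bigr]
 \le B\sum_\alpha p_\alpha\sum_{\bn\in\mathcal N}\E\bigl[W_i\|T_\theta\lambda_{\bn,\alpha}\|_q^q\bigr].
\]
The induction hypothesis and \eqref{eq:mass} complete the proof.
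\end{proof}

\subsection{Conclusion of the proof}\label{subsec:conclusion}
The numbers $q$, $C_1$ and $\Gamma$ do not depend on $L$. We can therefore fix a multiple $L$ of $K$ so large that
\[
 B\le2^{5l\eps_0L(q-1)}.
\]
Let $\mu$ be a finite measure on $[0,1)^d$, let $\lambda$ be its image under $p\mapsto2^np$, and put $i=\lfloor n/L\rfloor$. The measure $\lambda$ is carried by at most $2^{lL}$ strips of height $2^{iL}$. Apply Proposition~\ref{prop:induction} to each strip and to each function $h$ in the decomposition of $\psi$. The number of terms is bounded independently of $n$, so
\[
 \E\bigl[W_i\|\lambda_\theta*\psi\|_q^q\bigr]\le C2^{5l\eps_0n(q-1)}[\lambda]_q.
\]
If $N_n(\kappa)\le\eps_0^2n$, then at most $\eps_0n/L$ of the events $G_0,\ldots,G_{i-1}$ fail. In that case $W_i\ge2^{-l\eps_0n(q-1)}$. Since $6l\eps_0=\eps$, the identities \eqref{eq:dilation} give \eqref{eq:estimate}. This proves Theorem~\ref{thm:estimate}. \qed

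\section{Densities and conditional measures}\label{sec:measures}

We prove Theorem~\ref{thm:measures}. After a translation and a dilation, $\mu$ is carried by $[0,1)^d$. There is $C_\mu\ge1$ with $\mu(P)\le C_\mu2^{-ns}$ for $P\in\DD_n$. Hence, for $1<q\le2$,
\begin{equation}\label{eq:frostman}
 \sum_{P\in\DD_n}\mu(P)^q\le C_\mu2^{-ns(q-1)}.
\end{equation}

Fix a small $\eps>0$, and let $\eta$ be as in Theorem~\ref{thm:estimate}. It is important that $\eta$ does not depend on $\kappa$. By \BC, countably many events of the form
\[
 \Omega'=\{N_n(\kappa)\le\eta n\text{ for all }n\ge n_0\}
\]
cover $\Omega$ up to a null set. Under \UBC\ we can take $\Omega'=\Omega$. Fix one such event, let $q$ be the corresponding exponent, and write $\E'F=\E[\ind_{\Omega'}F]$. For every finite measure $\mu'$ on $[0,1)^d$ and every $n\ge1$,
\begin{equation}\label{eq:restricted}
 \E'\|\mu'_\theta*\psi_n\|_q^q\le C2^{n(q-1)(k+\eps)}\sum_{P\in\DD_n}\mu'(P)^q.
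\end{equation}
For $n\ge n_0$ this is Theorem~\ref{thm:estimate}. For $n<n_0$ it follows from Young's inequality after enlarging $C$. The conclusions below follow from the convergence of series whose terms are Borel functions of $\theta$. So the statements that hold almost surely also hold for $\nu$-almost every $\theta$.

\subsection{Dimension of the projections}
Suppose that $s\le k$. We have $\phi_n=\phi_0+\psi_1+\cdots+\psi_n$. By \eqref{eq:frostman}, \eqref{eq:restricted} and Minkowski's inequality,
\[
 \bigl(\E'\|\mu_\theta*\phi_n\|_q^q\bigr)^{1/q}
 \le C\sum_{j=0}^n2^{j(k-s+\eps)/q'}\le C2^{n(k-s+\eps)/q'}.
\]
Lemma~\ref{lem:basic}(ii) gives $\E'\sum_{Q\in\DD_n}\mu_\theta(Q)^q\le C2^{-n(q-1)(s-\eps)}$. Almost surely on $\Omega'$, the series in Lemma~\ref{lem:basic}(iii) therefore converges for $\rho=\mu_\theta$ and $t=s-2\eps$. Thus $\dimH\mu_\theta\ge s-2\eps$. Taking the union of the events $\Omega'$, and then letting $\eps\downarrow0$ along a sequence, proves part (i).

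\subsection{Construction of the densities}
Suppose that $s>k$ and $2\eps<s-k$, and put $t=s-k-\eps$. For $j\ge0$, let $\mathcal S_j$ be the family of strips of height $2^{-j}$ that meet $[0,1)^d$. Write $\mu^S=\mu|_S$.

For $n>j$, each cube of $\DD_n$ in $[0,1)^d$ lies in exactly one $S\in\mathcal S_j$. Summing \eqref{eq:restricted} over these strips gives
\[
 \E'\sum_{S\in\mathcal S_j}\|\mu^S_\theta*\psi_n\|_q^q\le C2^{-n(q-1)t}.
\]
By Lemma~\ref{lem:basic}(i) and \eqref{eq:dilation}, we also have, for every value of $\theta$,
\[
 \sum_{S\in\mathcal S_j}\|\mu^S_\theta*\phi_j\|_q^q
 \le C2^{jk(q-1)}\sum_{P\in\DD_j}\mu(P)^q\le C2^{-j(q-1)t}.
\]
Since $t>0$, the series $\mu^S_\theta*\phi_j+\sum_{n>j}\mu^S_\theta*\psi_n$ converges absolutely in $L^q$, almost surely on $\Omega'$. Its partial sums are $\mu^S_\theta*\phi_n$, which tend to $\mu^S_\theta$ as distributions. So $\mu^S_\theta$ has a density $f^S_\theta$, and Minkowski's inequality gives
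\begin{equation}\label{eq:strips}
 \E'\sum_{S\in\mathcal S_j}\|f^S_\theta\|_q^q\le C2^{-j(q-1)t}.
\end{equation}
The case $j=0$ gives the density $f_\theta$ of $\mu_\theta$. It also gives the last assertion of Theorem~\ref{thm:measures}.

\subsection{Dimension of the conditional measures}
By \eqref{eq:strips}, almost surely on $\Omega'$,
\[
 \int_{\R^k}\sum_{j\ge0}2^{j(q-1)(t-\eps)}\sum_{S\in\mathcal S_j}f^S_\theta(z)^q\dd z<\infty.
\]
Fix such a $\theta$. By uniqueness of Radon--Nikodym derivatives, for $\mu_\theta$-almost every $z$ we have $0<f_\theta(z)<\infty$ and
\[
 \mu_{\theta,z}(S)=f^S_\theta(z)/f_\theta(z)
\]
for all of the countably many strips $S$. Hence the image of $\mu_{\theta,z}$ under $(x,y)\mapsto y$ satisfies the hypothesis of Lemma~\ref{lem:basic}(iii) with exponent $t-\eps$. This map is Lipschitz, so $\dimH\mu_{\theta,z}\ge s-k-2\eps$. Taking the union of the events $\Omega'$ and letting $\eps\downarrow0$ completes the proof of Theorem~\ref{thm:measures}. \qed

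\section{Borel sets}\label{sec:sets}

We use Frostman's lemma in the following form \cite[Theorem~8.8]{Mattila95}. If $A$ is Borel and $0<s<\dimH A$, then a compact subset of $A$ carries a probability measure $\mu$ with $\mu(B(p,r))\le Cr^s$ for all $p$ and $r$.

\subsection{Projections and fibres}
\begin{proof}[Proof of Theorem~\ref{thm:sets}]
The inequality $\dimH\pi_\theta A\le\min\{k,\dimH A\}$ holds for every $\theta$. For each rational $0<s<\dimH A$, apply Theorem~\ref{thm:measures} to a measure given by Frostman's lemma, and discard the countably many $\nu$-null sets. The measure $\mu_\theta$ is carried by $\pi_\theta A$, which proves \eqref{eq:main}.

Given $0\le t<\dimH A-k$, choose a rational $s$ with $t+k<s<\dimH A$. For $\mu_\theta$-almost every $z$, the measure $\mu_{\theta,z}$ is carried by $A\cap\pi_\theta^{-1}\{z\}$ and has dimension greater than $t$. These $z$ form a set of positive Lebesgue measure because $\mu_\theta\ll\LL^k$.
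\end{proof}

\subsection{A set of directions of dimension zero}
\begin{proof}[Proof of Corollary~\ref{cor:zero}]
For each integer $g\ge2$, let $q_g$ and $C_g$ be given by Theorem~\ref{thm:estimate} with $\eps=1/g$, $\kappa=4^{-g-1}$ and $D=\sqrt{kl}$. Choose $0=n_2<n_3<\cdots$ such that
\begin{equation}\label{eq:slow}
 C_g2^{-n/(gq_g')}\le n^{-3}\qquad(g\ge3,\ n\ge n_g).
\end{equation}
Put $g(n)=g$ for $n_g\le n<n_{g+1}$, and define $a_0=0$ and $a_{i+1}=a_i+g(a_i)$. Let $\nu$ be the law of
\[
 \theta=\sum_{i\ge1}2^{-a_i}\omega_i,
\]
where all entries of the matrices $\omega_i$ are independent and uniform in $\{0,1\}$. Since $a_i/i\to\infty$, the support of $\nu$ has box dimension zero.

Let $\PP_j$ be generated by the $\omega_i$ with $a_i\le j$. This is a tree model with constant $D$. We have $\Var(u\cdot\omega_iv)=1/4$ for unit $u,v$, so $\gamma_j\ge4^{-g(n)-1}$ whenever $j\le n$. Let $\mu$ be a probability measure on $[0,1)^d$ satisfying the hypothesis of Theorem~\ref{thm:measures}. Take $n\ge n_3$, and write $g=g(n)$ and $q=q_g$. Theorem~\ref{thm:estimate} and \eqref{eq:frostman} give
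\begin{equation}\label{eq:zero}
 \bigl(\E\|\mu_\theta*\psi_j\|_q^q\bigr)^{1/q}\le C_\mu C_g\,2^{j(k-s+1/g)/q'}\qquad(1\le j\le n).
\end{equation}
The constants $C$ in the rest of the proof do not depend on $n$.

Suppose that $s>k$. For large $n$ we have $2/g\le s-k$, so the case $j=n$ of \eqref{eq:zero} is at most $C_\mu n^{-3}$. All the measures $\mu_\theta$ are supported in a fixed ball, and $\psi$ decays rapidly. Therefore
\[
 \|\mu_\theta*\psi_n\|_1\le C\|\mu_\theta*\psi_n\|_q+C2^{-n}.
\]
It follows that $\sum_n\|\mu_\theta*\psi_n\|_1<\infty$ almost surely, and hence that $\mu_\theta\ll\LL^k$.

Suppose that $s\le k$. Sum \eqref{eq:zero} over $j$, add the bounded term $\mu_\theta*\phi_0$, and use \eqref{eq:slow}. This gives
\[
 \bigl(\E\|\mu_\theta*\phi_n\|_q^q\bigr)^{1/q}\le Cn^{-2}2^{n(k-s+2/g)/q'}.
\]
By Lemma~\ref{lem:basic}(ii),
\[
 2^{n(q-1)(s-2/g)}\,\E\sum_{Q\in\DD_n}\mu_\theta(Q)^q\le Cn^{-2}.
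\]
Lemma~\ref{lem:basic}(iii), with $t_n=s-2/g(n)$, shows that $\dimH\mu_\theta\ge s$ almost surely. Now \eqref{eq:main} follows from Frostman's lemma as before.
\end{proof}

\subsection{Pinned distances}
\begin{proof}[Proof of Corollary~\ref{cor:distance}]
The map $\Phi(p)=(|p|^2,-2p)$ is a locally bi-Lipschitz embedding of $\R^l$ onto a closed subset of $\R\times\R^l$. So $\Phi(A)$ is a Borel set with the same dimension as $A$. Moreover,
\[
 \pi_\theta\Phi(p)=|p-\theta|^2-|\theta|^2.
\]
The square root is locally bi-Lipschitz on $(0,\infty)$. The first assertion therefore follows from Theorem~\ref{thm:sets} applied to $\Phi(A)$.

If $A$ is self-similar, its similarities preserve its affine hull. We may thus assume that this hull is $\R^l$. A self-similar measure with positive weights has support $A$, and it satisfies \UBC\ by example (b). The first assertion applies to this measure.
\end{proof}

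\section{Prospects and open questions}\label{sec:prospects}

We close with three problems that the argument leaves open.

\emph{How sparse can the directions be?}
In Corollary~\ref{cor:zero} the gaps $a_{i+1}-a_i$ tend to infinity at a rate that we did not compute. What is the fastest growth for which \eqref{eq:main} holds for all Borel sets? More generally, is there a geometric description of the measures $\nu$ with this property?

\emph{The range of exponents.}
For the Cantor measure, our proof gives \eqref{eq:estimate} only for $q$ very close to $1$, depending on $\eps$. Taking $\mu$ to be a modulated density, as Proposition~\ref{prop:induction} allows, ties the estimate to the moments of $\widehat\nu$. For positive measures we do not know the best exponent. Given $s>1$, for which $q$ does every $s$-dimensional Frostman measure in the plane have an $L^q$ density in almost every direction of the Cantor set?

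\emph{Nonlinear and degenerate families.}
Each step of Proposition~\ref{prop:induction} uses only the bilinear interaction between a small change of position and a small change of parameter. This suggests a version for the transversal families of Peres and Schlag \cite{PS}. The restricted families in \cite{FO,GGW} fail \BC, since the variance of $u\cdot\theta v$ degenerates for some $v$ at each point of the curve. Do those projection theorems hold for almost every parameter with respect to any Ahlfors regular measure of positive dimension on the curve?

\end{document}
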